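\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\md}{\mathbf{m}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
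\newcommand{\wei}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Asymptotic stability of solitary waves in generalized Gross--Neveu model\\ without symmetry restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the nonlinear Dirac equation in (1+1)D with scalar self-interaction of quintic or higher order. We prove that solitary waves are asymptotically stable under all small $H^1$ perturbations, at every frequency $\omega\in(0,1)$ at which the linearization has no eigenvalues or resonances besides those forced by symmetry. The limit is a moving bi-frequency solitary wave. For even perturbations the radiation scatters to a free wave. We prove that for general perturbations this is false: the solitary wave can push a fixed amount of charge ahead of itself forever. We also verify the spectral assumption, without numerics, for explicit nonlinearities.
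\end{abstract}

\section{Introduction}

The Soler model describes a spinor field with scalar self-interaction; its (1+1)D version is the massive Gross--Neveu model. The energy of such a field is strongly indefinite, so that even the boundedness of a perturbed solitary wave in $H^1$ has to be derived from dispersion.

Comech, Phan and Stefanov \cite{CPS} proved asymptotic stability in $H^1$ for nonlinearities of order at least five, under spectral assumptions which they checked numerically. Their perturbations have the parity of the solitary wave, which removes translations and the eigenvalues $\pm2\omega i$. Their frequencies satisfy $|\omega|<1/3$, which keeps these eigenvalues out of the essential spectrum. We remove both restrictions, for the same nonlinearities and in the same space. We then ask whether the full conclusion of \cite{CPS}, a decomposition into a solitary wave and a free wave, survives without parity. The answer is negative.

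Let us review related work. Pelinovsky and Stefanov \cite{PS} treated small solitons in one dimension with an external potential. Boussa\"id and Cuccagna \cite{BCu} treated three dimensions, under spectral assumptions and in a symmetry class. The eigenvalues $\pm2\omega i$ come from Galindo's $\mathbf{SU}(1,1)$ symmetry \cite{Gal}. Boussa\"id and Comech \cite{BC18} pointed out that a theorem for general perturbations must therefore allow bi-frequency waves as limits. Spectral stability of weakly relativistic waves was proved in \cite{BC19}. Very recently Boussa\"id, Comech, L\"uhrmann and McNulty \cite{BCLM} excluded nontrivial eigenvalues and resonances for the cubic model with $\omega$ near $1$. We know of no earlier asymptotic stability theorem for the translation-invariant Soler model without a symmetry restriction. For other one-dimensional equations, the radiation near a moving soliton has been described for spatially localized data \cite{KK,CG}. Local convergence for data in the energy space has been obtained from orbital stability and virial estimates \cite{Mar,Ria,CM}.

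The perturbation argument in \cite{CPS} handles a time-dependent phase. A time-dependent velocity adds a term of the same order as the Dirac operator, and our counterexample shows that the radiation cannot be compared with a free wave. We work with local balance laws instead. The nonlinearity is controlled by interaction estimates in the spirit of \cite{PV,IT}, derived from the div-curl lemma in the form used in \cite{WZ}. Local decay comes from a virial identity of the kind used in \cite{KMM}, together with a stationary estimate by the incoming flux. A virial identity is combined with spectral information in a different way in \cite{CM}. In the counterexample the solitary wave acts as a moving mirror. The observation that an accelerated mirror can narrow a velocity distribution is taken from \cite{SMR}. Impulses from wave packets with summable amplitudes also appear in \cite{CHS}, where they change the shape of a soliton of the energy-critical wave equation.

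Section~\ref{s:main} states the results, and Section~\ref{s:sw} describes the solitary waves and the linearization. Section~\ref{s:spec} contains the stationary estimate and Section~\ref{s:disp} the space-time estimates. Section~\ref{s:proof} proves stability, and Section~\ref{s:counter} constructs the counterexample. The Appendix verifies the spectral assumption in an example.

\section{Main results}\label{s:main}

With the mass equal to one, the generalized Gross--Neveu model is
\begin{equation}\label{GN}
i\p_t\psi=D_m\psi-f(\psi^*\beta\psi)\beta\psi,\qquad
D_m=-i\alpha\p_x+\beta,\quad \alpha=-\sigma_2,\quad\beta=\sigma_3,\qquad \psi(t,x)\in\C^2,
\end{equation}
where $f$ is real. Put $F(s)=\int_0^sf$ and $X=\{\psi:\ \psi(x)=\beta\psi(-x)\}$. Suppose that $\omega\in(0,1)$ and that for some $\Gamma>0$
\begin{equation}\label{exist}
F(s)<(1-\omega)s\quad(0<s<\Gamma),\qquad F(\Gamma)=(1-\omega)\Gamma,\qquad f(\Gamma)\ne1-\omega .
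\end{equation}
Then there is a solitary wave $e^{-i\omega t}\phi_\omega$ with $\phi_\omega=(\phi_1,\phi_2)\in X$ real and $|\phi_2|<\phi_1$ \cite{BeC,CPS}. Condition \eqref{exist} is open in $\omega$. The profile is a homoclinic orbit of a planar Hamiltonian system; it is smooth in $(x,\omega)$ and decays exponentially with all derivatives. We write $Q(\omega)=\norm{\phi_\omega}_{L^2}^2$.

A bar denotes componentwise complex conjugation. Equation \eqref{GN} is invariant under Lorentz transformations and under the group $G\cong\mathbf{SU}(1,1)$ of maps $\psi\mapsto a\psi+b\sigma_1\bar\psi$, $|a|^2-|b|^2=1$. This gives a six-parameter family of solutions
\begin{equation}\label{family}
g\big(e^{-i\omega t/\cosh\eta}\phi_{\omega,\eta}(x-y-t\tanh\eta)\big),\qquad
\phi_{\omega,\eta}(x)=e^{\eta\alpha/2}e^{i\omega x\sinh\eta}\phi_\omega(x\cosh\eta),\qquad g\in G.
\end{equation}

Linearizing at $e^{-i\omega t}\phi$, $\phi=\phi_\omega$, with the perturbation $e^{-i\omega t}\big(z_+e^{-i\tau t}+\overline{z_-e^{-i\tau t}}\big)$ leads to
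\begin{equation}\label{evp}
(D_m-f\beta-\omega\mp\tau)z_\pm=f'\cdot\big(\phi^T\beta(z_++z_-)\big)\beta\phi ,
\end{equation}
with $f,f'$ evaluated at $\phi^T\beta\phi$. Let $\xi(E)=\sqrt{E^2-1}$ be the branch which is continuous in $\Im E\ge0$ and has $\Im\xi\ge0$. For $\Im\tau\ge0$, we call a solution $z=(z_+,z_-)$ of \eqref{evp} \emph{outgoing} if it is bounded and
\[
\p_xz_\pm-i\sgn(x)\,\xi(\tau\pm\omega)z_\pm\to0\qquad\text{as }|x|\to\infty .
\]
Eigenfunctions and resonances, at thresholds or elsewhere on the real $\tau$-axis, are described by this single condition.

\begin{assumption}\label{ass}
We have $f\in C^\infty(\R)$, $f(s)=O(s^2)$ as $s\to0$, $\omega_0\in(0,1)$, and at $\omega=\omega_0$:
\begin{enumerate}
\item condition \eqref{exist} holds;
\item $Q'(\omega_0)\ne0$;
\item the only outgoing solutions are those produced by the symmetries: combinations of $(\phi,-\phi)$ and $(\phi',\phi')$ at $\tau=0$, multiples of $(\sigma_1\phi,0)$ at $\tau=-2\omega_0$, and multiples of $(0,\sigma_1\phi)$ at $\tau=2\omega_0$.
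\end{enumerate}
\end{assumption}

\begin{theorem}[Asymptotic stability]\label{thm:main}
Under Assumption~\ref{ass} there are $\epsilon_0>0$ and $C<\infty$ with the following property. If
\[
\epsilon:=\inf_{\gamma,\,x_0\in\R}\norm{\psi_0-e^{i\gamma}\phi_{\omega_0}(\cdot-x_0)}_{H^1}\le\epsilon_0,
\]
then the solution of \eqref{GN} with $\psi(0)=\psi_0$ exists for all $t\ge0$, and
\[
\psi(t,x)=g_\infty\big(e^{-i\theta(t)}\phi_{\omega_\infty,\eta_\infty}(x-y(t))\big)+\rho(t,x).
\]
Here $g_\infty\in G$, $|\omega_\infty-\omega_0|+|\eta_\infty|+\norm{g_\infty-1}\le C\epsilon$, the functions $\theta,y\in C^1$ satisfy $\dot\theta\to\omega_\infty/\cosh\eta_\infty$ and $\dot y\to\tanh\eta_\infty$, and
\[
\sup_{t\ge0}\norm{\rho(t)}_{H^1}\le C\epsilon,\qquad
\lim_{t\to\infty}\Big(\norm{\rho(t)}_{L^\infty}+\norm{\wei{\cdot-y(t)}^{-2}\rho(t)}_{H^1}\Big)=0 .
\]
\end{theorem}

\begin{theorem}[Even perturbations]\label{thm:even}
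If $\psi_0\in X$, then Theorem~\ref{thm:main} holds with Assumption~\ref{ass}(3) imposed only on solutions with $z_\pm\in X$. One can take $g_\infty=1$, $\eta_\infty=0$, $y\equiv0$, and there is $h\in H^1$ such that
\begin{equation}\label{scatter}
\lim_{t\to\infty}\norm{\rho(t)-e^{-itD_m}h}_{H^1}=0 .
\end{equation}
\end{theorem}

\begin{theorem}[Failure of scattering]\label{thm:counter}
Let Assumption~\ref{ass} hold, and let $f$ vanish near $0$. Then every $H^1$-neighborhood of $\phi_{\omega_0}$ contains initial data for which \eqref{scatter} holds for no $h\in H^1$.
\end{theorem}

\begin{proposition}\label{prop:example}
Let $\chi\in C^\infty(\R)$ vanish on $[-1,1]$ and equal $1$ outside $[-2,2]$. For small $\sigma>0$ and $0<\delta<\delta_0(\sigma)$, Assumption~\ref{ass} holds for
\[
f(s)=\tfrac12\delta^2\chi(s/\delta)\big(2s+\sigma(3s^2-2s^3)\big),\qquad\omega_0=1-\tfrac12\delta^2 .
\]
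For these models Theorems~\ref{thm:main}--\ref{thm:counter} are therefore unconditional.
\end{proposition}

\begin{remark}
The spectral hypotheses of \cite{CPS} exclude nontrivial eigenvalues in $X$ and zeros of the Evans function on the essential spectrum. They imply those of Theorem~\ref{thm:even}, which thus extends the main theorem of \cite{CPS}. (Negative frequencies reduce to positive ones by $\psi\mapsto\sigma_1\bar\psi$, $f(s)\mapsto f(-s)$.) The eigenvalues $\pm2\omega_0i$ may now be embedded in the essential spectrum, or lie at its edge. By $G$-invariance, Theorem~\ref{thm:main} also applies near every bi-frequency wave $g(e^{-i\omega_0t}\phi_{\omega_0})$.
\end{remark}

\begin{remark}
We do not treat the cubic case $f'(0)\neq0$, or linearizations with further eigenvalues. For pure powers $f(s)=s^k$, Assumption~\ref{ass}(3) remains a hypothesis; see \cite{CPS} for numerical evidence. Theorem~\ref{thm:counter} shows that \eqref{scatter} cannot be added to Theorem~\ref{thm:main}, but it does not decide whether \eqref{scatter} fails for pure powers.
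\end{remark}

\section{Solitary waves in characteristic variables}\label{s:sw}

\subsection{The family of solitary waves}

Put $\Psi=(u,v)=(\psi_1+i\psi_2,\,-i\psi_1-\psi_2)$, $\p_\pm=\p_t\pm\p_x$, and $u\wedge v=\Im(u\bar v)$. Then $|\Psi|^2=2|\psi|^2$ and $\psi^*\beta\psi=u\wedge v$. Equation \eqref{GN} becomes $\p_+u=(1-f)v$, $\p_-v=-(1-f)u$, that is,
\[
\p_t\Psi=\cA_0\Psi+N(\Psi),\qquad\cA_0=-\sigma_3\p_x+J,\qquad J(u,v)=(v,-u),\qquad N(\Psi)=-f(u\wedge v)J\Psi .
\]
The coefficients are real, and $G$ acts on each of $u,v\in\C=\R^2$ as $\mathbf{SL}(2,\R)$. The form
$\Omega(Z,Z')=\Im\int Z'^*Z\,dx$
is invariant under $G$ and translations. The operators $\cA_0$ and $N'(\Psi)$ are skew with respect to $\Omega$.

Let $\Phi_\omega$, $\Phi_{\omega,\eta}$ correspond to $\phi_\omega$, $\phi_{\omega,\eta}$. For $p=(\omega,\eta,y,g)$ put $\Phi_p=g\Phi_{\omega,\eta}(\cdot-y)$. For a path $p(t)$ put
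\[
\md=\big(\dot\omega,\ \dot\eta,\ \dot y-\tanh\eta,\ g^{-1}\dot g+i\omega/\cosh\eta\big)\in\R^6,
\]
using a fixed basis of the Lie algebra of $G$. Let $\zeta_1(p),\dots,\zeta_6(p)$ be the derivatives of $\Phi_p$ in $\omega,\eta,y$ and along the corresponding left-invariant fields on $G$. Since \eqref{family} are solutions,
\begin{equation}\label{Phi-eq}
\p_t\Phi_p=\cA_0\Phi_p+N(\Phi_p)+\textstyle\sum_j\md_j\zeta_j(p).
\end{equation}
We set $\Pi_pZ=(\Omega(Z,\zeta_j(p)))_{j=1}^6$. At $p_0=(\omega_0,0,0,1)$ we write $\Pi=\Pi_{p_0}$ and $\cT=\operatorname{Span}\{\zeta_j(p_0)\}$.

\begin{lemma}\label{lem:sympl}
One has $\mathsf E:=\Omega(\p_x\Phi_p,\p_\eta\Phi_p)|_{p=p_0}>0$. If $Q'(\omega_0)\ne0$, then $\Omega$ is nondegenerate on $\cT$.
\end{lemma}

\begin{proof}
In the variable $\psi$, the space $\cT$ is spanned by the real spinors $\p_\omega\phi$, $\phi'$, $\sigma_1\phi$ and the imaginary spinors $i\phi$, $i\phi^\sharp$, $i\sigma_1\phi$, where $\phi^\sharp=\omega x\phi+\frac12(\phi_2,-\phi_1)$. The form pairs only real with imaginary spinors. By parity and $\int\phi'\cdot\sigma_1\phi=\int(\phi_1\phi_2)'=0$, the matrix of the $L^2$ products is triangular. Its diagonal entries are $Q'/2$, $-\mathsf E/2$ and $Q$, where
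$\mathsf E=\omega Q+\int(\phi_1\phi_2'-\phi_2\phi_1')$.
Write $\phi=\sqrt s\,(\cosh\vartheta,\sinh\vartheta)$. The stationary equation gives
\begin{equation}\label{first-int}
s'=-2\omega s\sinh2\vartheta,\qquad\omega s\cosh2\vartheta=s-F(s).
\end{equation}
Hence $\vartheta$ is bounded, and the integral in $\mathsf E$ equals $\int s\vartheta'=2\omega\int s\vartheta\sinh2\vartheta>0$.
\end{proof}

\subsection{Linearization at a solitary wave}

The linearized operator $\cA=\cA_0+i\omega_0+N'(\Phi_{\omega_0})$ is $\R$-linear. We complexify it, together with $\cT$ and $\Pi$, by regarding $Z$ and $\bar Z$ as independent functions $z_+$ and $z_-$. Then \eqref{evp} reads $(\cA+i\tau)z=0$, or
\begin{equation}\label{channels}
(\cA_0+iE_\pm)z_\pm=(\mathcal Vz)_\pm,\qquad E_\pm=\tau\pm\omega_0,
\end{equation}
with an exponentially decaying matrix $\mathcal V(x)$. Differentiating \eqref{family} shows that $\cT$ is invariant under $\cA$, with the eigenvectors listed in Assumption~\ref{ass}(3). The $\Omega$-projection onto $\cT$ is defined on polynomially bounded functions and commutes with $\cA$. Hence a polynomially bounded solution of \eqref{channels} has $\Pi z=0$ if $\tau\ne0,\pm2\omega_0$. Moreover, given parts (1) and (2), Assumption~\ref{ass}(3) is equivalent to
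\begin{equation}\label{no-out}
z\ \text{outgoing},\quad\Pi z=0\qquad\Longrightarrow\qquad z=0 .
\end{equation}

\section{Spectral theory for the linearized operator}\label{s:spec}

For $z=(u,v)$ let $j(z)=|u|^2-|v|^2$ be the charge flux. For $k\in C_c^\infty(\R^2)$ and $E\in\R$ put $k_Ez=e^{iEt}\,k*(e^{-iEt}z)$, with convolution in $(t,x)$. Let $\norm z_\cW=\norm{\wei x^{-2}z}_{H^1}$. The next estimate takes the place of the limiting absorption principle. It is uniform across the thresholds and the eigenvalues $\tau=\pm2\omega_0$.

\begin{proposition}\label{prop:stat}
For each $\kappa>0$ there are real $k^\pm\in C_c^\infty((0,1)\times(-1,1))$ such that, for every sufficiently large $R$, all $\tau\in\R$ and all $z\in\cW$,
\begin{equation}\label{stat}
\int\wei x^{-6}|z|^2\le\cF(\tau,z)+\kappa\norm z_\cW^2+C_{\kappa,R}\Big(\norm{\wei x^{-2}(\cA+i\tau)z}_{L^2}^2+|\Pi z|^2\Big),
\end{equation}
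where
$\cF(\tau,z)=\sum_{\varsigma=\pm}\big[j(k^-_{E_\varsigma}z_\varsigma)(-R)-j(k^+_{E_\varsigma}z_\varsigma)(R)\big]$.
\end{proposition}

\begin{proof}
{\bf Free solutions.} For real $E$, the equation $(\cA_0+iE)z=0$ reads
\[
z'=B_Ez,\qquad B_E=\begin{bmatrix}iE&1\\1&-iE\end{bmatrix},\qquad B_E^2=-\xi^2,\qquad\xi=\xi(E).
\]
For its solutions $j(z)$ is constant. Put $\mu=E-\xi$; then $|\mu|\le1$ and $\mu^{-1}=E+\xi$. One has $v+i\mu u=0$ exactly when $z$ is a multiple of $(1,-i\mu)e^{i\xi x}$. If $|E|>1$, then $u=Ae^{i\xi x}+Be^{-i\xi x}$ and $v=\p_+u$, where $\p_+=\p_x-iE$ multiplies the two terms by $-i\mu$ and $-i/\mu$. Therefore
\[
j(\p_+^nz)=(1-\mu^2)\big(\mu^{2n}|A|^2-\mu^{-2n-2}|B|^2\big),\qquad|v+i\mu u|^2=\mu^{-2}(1-\mu^2)^2|B|^2,
\]
and so
\begin{equation}\label{flux-id}
-j(\p_+^nz)=|v+i\mu u|^2\sum_{l=-n}^{n-1}\mu^{2l}-\mu^{2n}j(z)\ \ge\ n|v+i\mu u|^2-|j(z)| .
\end{equation}
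By continuity this holds at $E=\pm1$ too. If $|E|<1$ and $z$ decays at $+\infty$, then $j(\p_+^nz)$, $j(z)$ and $v+i\mu u$ all vanish. The reflection $(u,v,x)\mapsto(v,-u,-x)$ gives the corresponding statements at $-\infty$; it interchanges $\p_\pm$ and reverses $j$.

\smallskip\noindent
{\bf Exact solutions.} Let $\cS$ be the set of $(\tau,z)$ with $\tau\in\R$, $(\cA+i\tau)z=0$, $\Pi z=0$ and $\norm z_\cW\le1$. On $\cS$ we have $|z|\lesssim\wei x^2$ and $|\mathcal Vz|\lesssim e^{-4c|x|}$ for some $c>0$. We claim that, uniformly on $\cS$,
\begin{equation}\label{asympt}
z_\varsigma=z_\varsigma^\infty+O(e^{-cx}),\qquad x\ge0,
\end{equation}
where $z_\varsigma^\infty$ is a free solution of energy $E_\varsigma$ which decays if $|E_\varsigma|<1$. Indeed, $z_\varsigma'=B_Ez_\varsigma+h$ with $h=O(e^{-4c|x|})$, and $|e^{xB_E}|\lesssim\wei xe^{|x|\Im\xi}$ uniformly in $E\in\R$. If $\Im\xi\le2c$, take $z_\varsigma^\infty=z_\varsigma+\int_x^\infty e^{(x-x')B_E}h(x')\,dx'$; this is polynomially bounded for $x\ge0$. If $\Im\xi>2c$, then $B_E$ is uniformly hyperbolic, and variation of constants gives \eqref{asympt} with $z_\varsigma^\infty=0$.

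Let $\iota(\tau,z)$ be the sum of the limits of $|v+i\mu u|^2$ at $+\infty$ and of $|u-i\mu v|^2$ at $-\infty$, over both components $z_\varsigma=(u,v)$. By \eqref{asympt} these limits are uniform. Hence $\iota$ is continuous on $\cS$ for the weak topology of $\cW$. If $\iota=0$, then $z$ is outgoing, and $z=0$ by \eqref{no-out}.

The equation gives $\norm{\wei x^{-2}z}_{L^2}\lesssim|\tau|^{-1}$. Thus $\int\wei x^{-6}|z|^2\le\kappa/4$ when $|\tau|$ exceeds some $\tau_0$. The rest of $\cS$ is compact, and this integral is continuous on it. Consequently there is $C_1$ such that
\begin{equation}\label{iota}
\int\wei x^{-6}|z|^2\le\kappa/4+C_1\mathbf 1_{|\tau|\le\tau_0}\,\iota(\tau,z)\qquad\text{on }\cS .
\end{equation}

Take $k\ge0$ in $C_c^\infty((0,1)\times(-1,1))$, even in $x$, with integral one. On free solutions $k_E$ is multiplication by $\iint k\,e^{iEt}\cos\xi x$. For $|E|\ge1$ this number has modulus at most $1$. If the support of $k$ is close enough to the origin, its modulus is at least $1/2$ for $1\le|E|\le\tau_0+1$. Put $k^\pm=n^{-1/4}\p_\pm^nk$. Evaluating at $x=0$ shows that $|j(z^\infty_\varsigma)|\lesssim1$. By \eqref{flux-id} and \eqref{asympt},
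\[
\cF\ge\tfrac14n^{1/2}\mathbf 1_{|\tau|\le\tau_0}\,\iota-Cn^{-1/2}-C_{k,n}R^2e^{-cR}\qquad\text{on }\cS .
\]
Choose $n$ large, and then let $R$ be large. With \eqref{iota} we obtain
\begin{equation}\label{on-S}
\int\wei x^{-6}|z|^2\le\cF(\tau,z)+\kappa/2\qquad\text{on }\cS .
\end{equation}

\smallskip\noindent
{\bf General $z$.} Suppose that \eqref{stat} fails with the constant $l$ at $(\tau_l,z_l)$, where $\norm{z_l}_\cW=1$ and $l\to\infty$. Since $|\cF|\le C_{\kappa,R}\norm{\wei x^{-2}z}_{L^2}^2$, we get $\Pi z_l\to0$ and $\wei x^{-2}(\cA+i\tau_l)z_l\to0$ in $L^2$, while $\int\wei x^{-6}|z_l|^2-\cF(\tau_l,z_l)\ge\kappa$. If $|\tau_l|\to\infty$, then $\wei x^{-2}z_l\to0$ in $L^2$, which is impossible. Otherwise a subsequence converges weakly to an element of $\cS$ which violates \eqref{on-S}.
\end{proof}

\section{Dispersive estimates near a moving solitary wave}\label{s:disp}

Let $p(t)$, $0\le t\le T$, be a $C^1$ path, and put $r=x-y(t)$, $w=\wei r^{-6}$. Let $Z\in C([0,T],H^1)$ solve
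\begin{equation}\label{Z-eq}
\p_tZ=\cA_0Z+N(\Phi_p+Z)-N(\Phi_p)+H .
\end{equation}
We use the following norms on $[0,T]\times\R$:
\[
\norm Z_\cL=\norm{\wei r^{-2}Z}_{L^2_tH^1_x},\qquad\norm Z_\cX=\norm Z_{L^\infty_tH^1_x}+\norm Z_\cL,\qquad\norm H_\cY=\norm{\wei r^4H}_{L^2_tH^1_x}.
\]
Put $\cN=\norm Z_\cX+\norm H_\cY$. Throughout this section we assume that, for a sufficiently small $\epsilon$,
\begin{equation}\label{small}
\sup_t\Big(|\omega-\omega_0|+|\eta|+\operatorname{dist}(g,\mathbf U(1))+|\md|\Big)+\norm\md_{L^1_t}+\cN\le\epsilon .
\end{equation}
No constant depends on $T$ or $\epsilon$. The goal is the following estimate.

\begin{proposition}\label{prop:main}
One has $\norm Z_\cX^2\lesssim\cD$, where $\cD=\norm{Z(0)}_{H^1}^2+\norm H_\cY^2+\norm{\Pi_pZ}_{L^2_t}^2$.
\end{proposition}

By continuous dependence in $H^1$, we may assume in the proofs that $Z(0)$ and $H$ are smooth and rapidly decaying.

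\subsection{Balance laws}

From now on $Z=(u,v)$, $s=u\wedge v$, $M=1-f(s)$ and $M_\pm=\p_\pm M$. Since $f'(0)=0$, we have $|\p M|\lesssim|s||\p s|$, where $\p$ is the space-time gradient. Put
\[
\cR=N(\Phi_p+Z)-N(\Phi_p)-N(Z)=\int_0^1\!\!\int_0^1N''(\lambda\Phi_p+\lambda'Z)(\Phi_p,Z)\,d\lambda\,d\lambda' .
\]
Then $|\cR|\lesssim w|Z|$ and $|\p_\pm\cR|\lesssim w(|Z|+|\p_\pm Z|)$. Define $(e_1,e_2)=\cR+H$ and
\[
\hat u=Mv-2u_x+\cR_1,\qquad\hat v=-Mu+2v_x+\cR_2 .
\]
Equation \eqref{Z-eq} and its derivatives give
\begin{equation}\label{system}
\begin{aligned}
\p_+u&=Mv+e_1,&\qquad\p_-u&=\hat u+H_1,&\qquad\p_+\hat u&=-M^2u+M_-v+e_3,\\
\p_-v&=-Mu+e_2,&\p_+v&=\hat v+H_2,&\p_-\hat v&=-M^2v-M_+u+e_4,
\end{aligned}
\end{equation}
where $e_3=Me_2+\p_-\cR_1-2\p_xH_1$ and $e_4=-Me_1+\p_+\cR_2+2\p_xH_2$. Thus
\begin{equation}\label{e34}
|e_3|\lesssim w(|Z|+|\hat u|)+|H|+|H_x|,\qquad|e_4|\lesssim w(|Z|+|\hat v|)+|H|+|H_x| .
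\end{equation}
It will matter that $\hat v$ is absent from the first bound and $\hat u$ from the second. Put $\bd=|Z|+|\hat u|+|\hat v|\sim|Z|+|Z_x|$ and $\be=|H|+\sum_j|e_j|$. Then
\[
\norm{\wei r^4\be}_{L^2_{t,x}}+\norm H_{L^2_tL^\infty_x}\lesssim\cN,\qquad\iint\be\,\bd\lesssim\cN^2 .
\]

The system \eqref{system} has real coefficients. It therefore holds for each \emph{real component}, that is, after one $\R$-linear map $\C\to\R$ has been applied to $u,v,\hat u,\hat v,e_j,H_j$. For each real component,
\begin{align}
\p_+(u^2)+\p_-(v^2)&=2ue_1+2ve_2,\label{B0}\\
\p_+(\hat u^2)+\p_-(M^2u^2)&=2M_-(Mu^2+\hat uv)+2\hat ue_3+2M^2uH_1,\label{B1}\\
\p_+(M^2v^2)+\p_-(\hat v^2)&=2M_+(Mv^2-u\hat v)+2\hat ve_4+2M^2vH_2.\label{B2}
\end{align}
The right-hand sides have $L^1_{t,x}$ norm $O(\cN^2+\cE)$, where
\[
\cE=\iint|\p M|\big(|Z|^2+|\hat u||v|+|u||\hat v|\big).
\]

\subsection{Interaction estimates}

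We first need an inequality for functions of one variable.

\begin{lemma}\label{lem:line}
Let $u,v,\hat u,M$ be real $C^1$ functions on a compact interval, with $|M-1|\le1/10$ and $\norm u_{L^2}+\norm u_{L^\infty}+\norm v_{L^\infty}\le n$. Put $\nu=Mu^2+\hat uv$ and
\[
b=\norm{u'-Mv}_{L^1}+\norm{\hat u'+M^2u}_{L^1}+n^{-1}\norm{\nu'}_{L^2}+\sum_{\rm endpoints}(|u|+|\hat u|).
\]
Then $\sup|u|^3\le Cn^2b$ with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $A=\sup|u|>0$, and suppose that $2n^2b\le\kappa A^3$ for a small absolute $\kappa$. Measure the variable in units of $n^2/A^2$, and $u,v,\hat u$ in units of $A$, $A^3/n^2$, $n^2/A$. Since $A\le n$, in these units
\[
\sup|u|=1,\qquad\int u^2\le1,\qquad\norm{u'-Mv}_{L^1},\ \norm{\hat u'+M^2u}_{L^1},\ \norm{\nu'}_{L^2}\le\kappa,
\]
and $|u|,|\nu|\le\kappa$ at the endpoints. The primitive of $Mv$ which vanishes at the left endpoint differs from $u$ by at most $2\kappa$. Its modulus is therefore maximal at an interior point $t_0$, where $v=0$ and $|u|\ge1-4\kappa$. Thus $\nu(t_0)=M(t_0)+O(\kappa)$.

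Put $L=1/\kappa$. Within distance $L$ of $t_0$ the function $\nu$ changes by at most $\sqrt\kappa$. Hence $[t_0,t_0+L]$ lies in our interval, and on it $1/2\le\nu\le3/2$ and $|\hat uv|\le3$. Somewhere in $[t_0,t_0+4]$ we have $|u|\le1/2$. So at some point of $[t_0,t_0+4]$ we have $|v|\ge1/10$ and $|\hat u|\le30$. It follows that $|\hat u(t_0)|\lesssim1$ and that $|\hat u|\lesssim\sqrt L$ on $[t_0,t_0+L]$. Choose $t_1\in[t_0+L/2,t_0+L]$ with $u(t_1)^2\le2/L$. Integrating
\[
(u\hat u)'=M\nu-2M^2u^2+(u'-Mv)\hat u+u(\hat u'+M^2u)
\]
over $[t_0,t_1]$ gives $L\lesssim1+\kappa\sqrt L$. This is false for small $\kappa$.
\end{proof}

\begin{lemma}\label{lem:inter}
One has $\norm Z_{L^8_{t,x}}\lesssim\cN$, $\norm{\p M}_{L^{4/3}_{t,x}}\lesssim\cN^4$, and $\cE\lesssim\cN^6$.
\end{lemma}

\begin{proof}
By continuity in the length of the time interval, it suffices to prove this under the hypothesis $\cE\le\cN^2$. Each of \eqref{B0}--\eqref{B2} then has the form $\p_+A+\p_-B=O_{L^1}(\cN^2)$, with $A,B\ge0$ and $\int(A+B)\,dx\lesssim\cN^2$. Integration over one side of a characteristic line gives, for every $c$,
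\begin{equation}\label{null-flux}
\int_{x-t=c}(|Z|^2+|\hat v|^2)\,dt+\int_{x+t=c}(|Z|^2+|\hat u|^2)\,dt\lesssim\cN^2 .
\end{equation}
For two such laws, the time derivative of $\iint_{x<x'}(A_1+B_1)(x)\,(A_2+B_2)(x')\,dx\,dx'$ equals $2\int(A_1B_2-A_2B_1)\,dx$ plus the contribution of the sources. This gives the div-curl estimate
\begin{equation}\label{divcurl}
\Big|\iint(A_1B_2-A_2B_1)\Big|\lesssim\cN^4 .
\end{equation}

\smallskip\noindent
{\bf The scalar $s$.} Squares of linear forms span the quadratic forms on $\R^2$, so $(a\wedge b)^2=\sum c_{jl}\ell_j(a)^2\ell_l(b)^2$ with fixed linear forms $\ell_j$. Apply \eqref{divcurl} to \eqref{B1} for $\ell_j$ and \eqref{B0} for $\ell_l$, and sum. Since $u\wedge u=0$, we get $\iint(\hat u\wedge v)^2\lesssim\cN^4$. Similarly $\iint(u\wedge\hat v)^2\lesssim\cN^4$. Now $\p_-s=\hat u\wedge v+O(\be|Z|)$ and $\p_+s=u\wedge\hat v+O(\be|Z|)$, so
\begin{equation}\label{ds}
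\norm{\p s}_{L^2_{t,x}}\lesssim\cN^2 .
\end{equation}
Integrate the derivative of $|s|^{3/2}$ along a characteristic and use \eqref{null-flux}. This gives $\sup|s|^3\lesssim|s(0,c)|^3+\cN^2\int|\p s|^2dt$ on the line, whence
\begin{equation}\label{sup-s}
\int\sup_{x\pm t=c}|s|^3\,dc\lesssim\cN^6 .
\end{equation}

\smallskip\noindent
{\bf A null form.} Fix a real component and put $q=\hat u\hat v+M^2uv$. For the laws \eqref{B1} and \eqref{B2} one has $A_1B_2-A_2B_1=q^2-2M^2uvq$. By \eqref{system},
$q=\p_-u\,\p_+v-\p_+u\,\p_-v+O(\be\bd+\be^2)$.
Therefore
\[
2uvq=\p_-(u^2v\,\p_+v)-\p_+(u^2v\,\p_-v)+O\big(\cN^2(\be\bd+\be^2)\big).
\]
Multiply by $M^2$ and integrate by parts. The boundary terms $2\int M^2u^2vv_x\,dx$ are $O(\cN^4)$. The terms containing $\p M$ are bounded by $C\cN^2\cE+C\cN^3\norm{\p M}_{L^2}\norm\be_{L^2}\lesssim\cN^4$. So \eqref{divcurl} yields $\norm q_{L^2_{t,x}}\lesssim\cN^2$.

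\smallskip\noindent
{\bf Conclusion.} For $\nu=Mu^2+\hat uv$ we find from \eqref{system}
\[
\p_+\nu=q+M_+u^2+M_-v^2+2Mue_1+ve_3+\hat uH_2,\qquad\norm{\p_+\nu}_{L^2_{t,x}}\lesssim\cN^2 .
\]
Apply Lemma~\ref{lem:line} on each line $x-t=c$, with $n=C\cN$. Since $|\dot y|\le1/2$, on this line $\norm\be_{L^1}\lesssim\norm{\wei r\be}_{L^2}$. Also $\norm{M_-v}_{L^1}\lesssim\cN\norm{M_-}_{L^2}$, by \eqref{null-flux}. Hence $\int b(c)^2dc\lesssim\cN^2$. The reflection $(u,v,\hat u,\hat v,x)\mapsto(v,-u,\hat v,-\hat u,-x)$ preserves the form of \eqref{system}, and we obtain
\begin{equation}\label{sup-u}
\int\Big(\sup_{x-t=c}|u|^6+\sup_{x+t=c}|v|^6\Big)dc\lesssim\cN^6 .
\end{equation}
We return to the complex-valued $u,v$. By \eqref{null-flux}, \eqref{sup-s}, \eqref{sup-u} and $s^2|u|^2\le|s|^3+|u|^6$,
\[
\iint\big(|Z|^8+s^2|u|^2|\hat v|^2+s^2|v|^2|\hat u|^2\big)\lesssim\cN^8 .
\]
The other two bounds follow from $|\p M|\lesssim|s||\p s|$, \eqref{ds} and H\"older's inequality.
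\end{proof}

\subsection{Weighted estimates}

\begin{lemma}\label{lem:energy}
One has
\begin{align}
\norm Z_{L^\infty_tH^1_x}^2+\iint w\,\bd^2&\lesssim\norm{Z(0)}_{H^1}^2+\iint w|Z|^2+\cN\norm H_\cY+\cE,\label{energy}\\
\norm Z_\cL^2&\lesssim\sup_t\norm Z_{H^1}\norm{Z_x}_{L^2}+\big(\norm\eta_{L^\infty_t}+\norm\md_{L^1_t}\big)\norm Z_{L^\infty_tH^1_x}^2
+\iint_{|r|\le2}|Z|^2+\iint\be\,\bd+\cE.\label{virial}
\end{align}
Both also hold, with $\cE=0$, if $N(\Phi_p+Z)-N(\Phi_p)$ in \eqref{Z-eq} is replaced by $N'(\Phi_p)Z$ or by $0$.
\end{lemma}

\begin{proof}
In the two linear cases we take $M=1$ and $\cR=N'(\Phi_p)Z$ or $\cR=0$; the proof is the same. All identities below are summed over real and imaginary parts.

Multiply \eqref{B1} by $h(r)=\exp(-K\int_0^r\wei\lambda^{-6}d\lambda)$, which is bounded above and below. This produces in $\frac d{dt}\int h(|\hat u|^2+M^2|u|^2)$ the term
\[
-K\int hw\big((1-\dot y)|\hat u|^2-(1+\dot y)M^2|u|^2\big).
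\]
For a large fixed $K$ it absorbs the term $Chw|\hat u|^2$ allowed by \eqref{e34}. Treat \eqref{B2} in the same way with the weight $1/h$. This proves \eqref{energy}.

For \eqref{virial} let $\varphi=\arctan r$, $Z^\flat=(Mv-\hat u,\,Mu+\hat v)$, and
\[
A=\varphi(\hat u^2-M^2v^2)+2M\varphi'uv+\varphi''v^2,\qquad
B=\varphi(M^2u^2-\hat v^2)-2M\varphi'uv-\varphi''u^2 .
\]
Suppose first that $\p_\pm r=\pm1$, and omit $e_j$, $H$, $\p M$ from \eqref{system}. Direct differentiation gives
\begin{equation}\label{vir-id}
\p_+A+\p_-B=\varphi'|Z^\flat|^2+2\varphi''Z\cdot Z^\flat+\varphi'''|Z|^2
=\varphi'\Big|Z^\flat+\frac{\varphi''}{\varphi'}Z\Big|^2+\frac{2(r^2-1)}{\wei r^6}|Z|^2 .
\end{equation}
The right-hand side is at least $c\wei r^{-4}\bd^2-C\mathbf 1_{|r|\le2}|Z|^2$. In general, make the substitution
\[
(u,\ v,\ \hat u,\ \hat v,\ \p_\pm,\ r)\ \mapsto\ \big(e^{-\eta/2}u,\ e^{\eta/2}v,\ e^{-3\eta/2}\hat u,\ e^{3\eta/2}\hat v,\ e^{\pm\eta}\p_\pm,\ r\cosh\eta\big).
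\]
It preserves the form of \eqref{system} up to errors $O(|\md|\bd)$, and $e^{\pm\eta}\p_\pm(r\cosh\eta)=\pm1+O(|\md|\wei r)$. In the new variables, \eqref{vir-id} therefore holds with left-hand side $\p_+(e^\eta A)+\p_-(e^{-\eta}B)$. The error is bounded by a multiple of $|\md|\bd^2+\be\bd$ plus the integrand of $\cE$. Finally, the terms $M^2u^2$ and $M^2v^2$ cancel in the density when $\eta=0$, so
\[
|e^\eta A+e^{-\eta}B|\lesssim\bd\,|Z_x|+\wei r^{-2}|Z|^2+|\eta|\bd^2 .
\]
Integrate, and use $\norm Z_{L^\infty_x}^2\le\norm Z_{L^2}\norm{Z_x}_{L^2}$.
\end{proof}

We have $\iint\be\bd\lesssim\iint w\bd^2+\cN\norm H_\cY$. Lemmas~\ref{lem:inter} and~\ref{lem:energy} thus give
\begin{equation}\label{reduce}
\cN^2\lesssim\cD+\iint w|Z|^2 .
\end{equation}

\begin{lemma}\label{lem:growth}
For every $\gamma>0$ one has $\norm{e^{t\cA}}_{H^1\to H^1}\le C_\gamma e^{\gamma t}$, $t\ge0$.
\end{lemma}

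\begin{proof}
The linear case of \eqref{energy} gives $\norm{e^{t\cA}z}_{H^1}^2\le C\norm z_{H^1}^2+C\int_0^t\norm{\wei x^{-3}e^{t'\cA}z}_{L^2}^2dt'$, with $C$ independent of $t$. The last term is a compact quadratic form on $H^1$. So the essential norms of $e^{t\cA}$ are bounded, and the essential growth bound is at most zero. If the growth bound of a strongly continuous semigroup exceeds its essential growth bound, then it is the real part of an eigenvalue of the generator \cite[Corollary~IV.2.11]{EN}. Assumption~\ref{ass}(3) excludes eigenvalues with positive real part.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

On bounded time intervals the estimate follows from Gronwall's inequality. Fix $\kappa$, and let $k^\pm$, $R$ be as in Proposition~\ref{prop:stat}.

\smallskip\noindent
{\bf The incoming flux.} For $1\le t\le T$ put $Y^\pm=k^\pm*Z$. Then
\[
\p_tY^\pm=-\sigma_3\p_xY^\pm+MJY^\pm+J[k^\pm*,M]Z+k^\pm*(\cR+H).
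\]
A translation of length $O(1)$ changes $M$ by $O(\norm{\p M}_{L^{4/3}})$ in $L^{4/3}$. By Lemma~\ref{lem:inter}, the commutator term therefore has $L^{8/7}$ norm at most $C_\kappa\cN^5$, while $\norm{Y^\pm}_{L^8}\le C_\kappa\cN$. Moreover
$\iint_{|r|>R}|k^\pm*(\cR+H)||Y^\pm|\le C_\kappa R^{-2}\cN^2$.
The time derivative of $\int_{\pm r>R}|Y^\pm|^2dx$ equals $\pm(j(Y^\pm)-\dot y|Y^\pm|^2)$ at $r=\pm R$, plus the contribution of these two sources. The charge at time $T$ is nonnegative, and at time $1$ it is at most $C_\kappa\cD$. Hence
\begin{equation}\label{incoming}
\int_1^T\big[j(Y^-)|_{r=-R}-j(Y^+)|_{r=R}\big]dt\le C_\kappa\cD+\big(C_\kappa R^{-2}+C_{\kappa,R}\,\epsilon\big)\cN^2 .
\end{equation}

\smallskip\noindent
{\bf The local norm.} Put $\tilde Z(t,x)=g(t)^{-1}Z(t,x+y(t))$. By \eqref{Z-eq} and \eqref{small},
\begin{equation}\label{frozen}
|\p_t\tilde Z-\cA\tilde Z|\lesssim\epsilon(|\tilde Z|+|\tilde Z_x|)+|H(t,x+y)|,\qquad
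|\Pi\tilde Z|\le|\Pi_pZ|+C\epsilon\norm{\wei x^{-2}\tilde Z}_{L^2}.
\end{equation}
Let $\chi(t)$ be a cutoff to $[0,T]$, equal to one on $[1,T-1]$, with $|\chi'|\le2$. Apply \eqref{stat} to the Fourier transform in $t$ of the pair formed by $\chi\tilde Z$ and its conjugate, and integrate in $\tau$. By Plancherel's theorem, $\int\cF\,d\tau$ is a fixed positive multiple of
\[
\int_\R\big[j(k^-*Z^\sharp)(t,-R)-j(k^+*Z^\sharp)(t,R)\big]dt,\qquad Z^\sharp=\chi e^{-i\omega_0t}\tilde Z .
\]
For $0\le t'\le1$ we have $y(t-t')=y(t)+O(\epsilon)$ and $g(t-t')=g(t)e^{i\omega_0t'}+O(\epsilon)$. Therefore
\[
Y^\pm(t,y(t)\pm R)=g(t)e^{i\omega_0t}(k^\pm*Z^\sharp)(t,\pm R)
\]
up to an error of norm at most $C_{\kappa,R}\,\epsilon\cN$ in $L^2(2,T-1)$. Also $j(gY)=j(Y)+O(\epsilon|Y|^2)$, since $g$ is close to a rotation. So \eqref{incoming} bounds $\int\cF\,d\tau$, up to terms coming from $Z$ on $[0,2]$ and $[T-2,T]$. With $I(t)=\int_0^t\norm{\wei r^{-2}Z}_{L^2}^2dt'$, we obtain
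\[
\iint w|Z|^2\le\big(C\kappa+C_\kappa R^{-2}+C_{\kappa,R}\,\epsilon\big)\cN^2+C_{\kappa,R}\big(\cD+I(T)-I(T-2)\big).
\]
Choose $\kappa$ small, then $R$ large, then $\epsilon$ small, and use \eqref{reduce}. The argument applies on every interval $[0,t]$. Thus for some $C_*>1$
\begin{equation}\label{almost}
I(t)\le\norm Z_{\cX[0,t]}^2\le C_*\big(\cD+I(t)-I(t-2)\big),\qquad0\le t\le T,
\end{equation}
where $I=0$ at negative times.

\smallskip\noindent
{\bf The term at the final time.} By \eqref{almost}, $I(t-2)-C_*\cD\le e^{-8\gamma}(I(t)-C_*\cD)$, where $e^{-8\gamma}=1-1/C_*$. For an even integer $L\le T$, iteration and \eqref{almost} give
\[
\norm{Z(T-L)}_{H^1}^2\lesssim\cD+e^{-4\gamma L}\norm Z_\cX^2 .
\]
Apply Duhamel's formula for $\cA$ on $[T-L,T]$. Use Lemma~\ref{lem:growth} for the initial term, and \eqref{frozen} with the boundedness of $e^{t\cA}$ on $L^2$ for the source. We get
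\[
I(T)-I(T-2)\lesssim C_L\cD+\big(e^{-2\gamma L}+C_L\epsilon^2\big)\norm Z_\cX^2 .
\]
Fix $L$ large, decrease $\epsilon$, and insert this into \eqref{almost}. \qed

\section{Proof of the main theorem}\label{s:proof}

\subsection{Modulation equations}

Equation \eqref{GN} is locally well-posed in the algebra $H^1$, and a solution continues as long as its norm stays bounded. By Lemma~\ref{lem:sympl} and the implicit function theorem, near the translates and rotations of $\Phi_{\omega_0}$ we can write
\[
\Psi(t)=\Phi_{p(t)}+Z(t),\qquad\Pi_{p(t)}Z(t)=0,
\]
with $p\in C^1$ and $\norm{Z(0)}_{H^1}\lesssim\epsilon$. By \eqref{Phi-eq}, $Z$ solves \eqref{Z-eq} with $H=-\sum\md_j\zeta_j(p)$.

Differentiating the solutions \eqref{family} in their parameters shows that $\frac d{dt}\zeta_j(p)-(\cA_0+N'(\Phi_p))\zeta_j(p)$ lies in the span of the $\zeta_l(p)$, up to an error $O(|\md|)$ in $L^2$. The terms linear in $Z$ therefore cancel when we differentiate $\Omega(Z,\zeta_j(p))=0$:
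\[
\sum_l\md_l\,\Omega(\zeta_l,\zeta_j)=O\big(|\md|\norm Z_{L^2}+\norm{\wei r^{-2}Z}_{L^2}^2\big).
\]
By Lemma~\ref{lem:sympl},
\begin{equation}\label{mod}
|\md|+\norm{\wei r^4H}_{H^1}\lesssim\norm{\wei r^{-2}Z}_{L^2}^2 .
\end{equation}

\subsection{Closing the estimates}

Write $g=\tilde ge^{-i\theta}$ with $\dot\theta=\omega/\cosh\eta$ and $\tilde g(0)=1+O(\epsilon)$. Then $\norm{\tilde g^{-1}\p_t\tilde g}\lesssim|\md|$. Suppose that $\norm Z_\cX\le K\epsilon$ on $[0,T]$. By \eqref{mod},
\[
\norm\md_{L^1\cap L^\infty}+\norm H_\cY\lesssim K^2\epsilon^2 .
\]
So $\omega$, $\eta$, $\tilde g$ change by $O(K^2\epsilon^2)$, and \eqref{small} holds with $CK\epsilon$ in place of $\epsilon$. Proposition~\ref{prop:main} gives $\norm Z_\cX\le C\epsilon+CK^2\epsilon^2$. For $K=4C$ and small $\epsilon_0$ this improves the assumed bound. Hence the solution is global and $\norm Z_\cX\lesssim\epsilon$ on $[0,\infty)$.

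Since $\md\in L^1$, the parameters $\omega$, $\eta$, $\tilde g$ have limits $\omega_\infty$, $\eta_\infty$, $g_\infty$. By Lemma~\ref{lem:inter}, $Z\in L^8_{t,x}$. Since $Z\in L^\infty_tH^1_x$ and $\p_tZ\in L^\infty_tL^2_x$, the function $Z$ is uniformly continuous, and so $\norm{Z(t)}_{L^\infty}\to0$. The function
\[
t\mapsto\int\wei r^{-4}\big(|\hat u|^2+|\hat v|^2+M^2|Z|^2\big)dx
\]
is integrable. So is its derivative, by \eqref{B1}, \eqref{B2} and Lemma~\ref{lem:inter}. Thus it tends to zero, and $\md\to0$ by \eqref{mod}. In the variables $\Psi$, the remainder $\rho$ differs from $Z$ by a term which is $O(\epsilon^2)$ and tends to zero in $H^1$. This proves Theorem~\ref{thm:main}. \qed

\subsection{Even perturbations}

Let $\psi_0\in X$. Then $\psi_0$ is within $O(\epsilon)$ of some $e^{i\gamma}\phi_{\omega_0}$. We modulate only $\omega$ and the phase; the other four orthogonality conditions hold by parity. Proposition~\ref{prop:stat} and Lemma~\ref{lem:growth} are then needed only on the invariant class $X$, where their proofs use only outgoing solutions in $X$. It remains to prove \eqref{scatter}.

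Write $D=-i\p_x$. We use the Strichartz estimate $\norm{e^{\pm it\wei D}h}_{L^4_tL^\infty_x}\lesssim\norm h_{H^\lambda}$, $\lambda>3/4$ \cite{NO}. It bounds the norm of a free wave in $\mathcal Z=L^4_tC^{1/8}_x$ by $\norm h_{H^1}$. For odd $h$, Plancherel's theorem in $t$ gives
\[
\int|e^{\pm it\wei D}h(x)|^2dt\lesssim\int\frac{\wei\xi\sin^2x\xi}{|\xi|}\,|\hat h(\xi)|^2d\xi\lesssim\wei x\norm h_{L^2}^2 .
\]
By duality, $\norm{\int e^{\pm it\wei D}\cG\,dt}_{H^1}\lesssim\norm\cG_\cY$ for odd $\cG$. The Christ--Kiselev lemma \cite{CK} states that an integral operator bounded from $L^p_t$ to $L^q_t$, $p<q$, with values in Banach spaces, stays bounded when truncated to earlier times. So the Duhamel operator maps odd sources in $\cY$, and all sources in $L^1_tH^1_x$, to $\mathcal Z$, and the resulting solutions scatter in $H^1$.

A unitary Fourier multiplier of order zero conjugates $\cA_0$ to $\operatorname{diag}(-i\wei D,i\wei D)$. It and its inverse are bounded on $C^{1/8}$ and on the polynomially weighted $H^1$ spaces. Let $W$ be one of the resulting components of $Z$, with even and odd parts $W_e$, $W_o$. Put $\vartheta=\tanh x$. The commutator $[\wei D,\vartheta]$ has a symbol of order zero which decays rapidly in $x$, so it maps $\cL$ to $\cY$. Hence the odd functions $W_o$ and $\vartheta W_e$ solve equations with odd sources of norm
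\[
\lesssim\epsilon+\norm{N(Z)}_{L^1_tH^1_x}\lesssim\epsilon+\epsilon\norm Z_{\mathcal Z}^4\qquad\text{in }\cY+L^1_tH^1_x .
\]
Now $W=W_o+\vartheta(\vartheta W_e)+(1-\vartheta^2)W_e$, and the last term is $O(\epsilon)$ in $L^2_tH^1_x\cap L^\infty_tH^1_x$. Thus $\norm Z_{\mathcal Z}\lesssim\epsilon+\epsilon\norm Z_{\mathcal Z}^4$ on every $[0,T]$, and $\norm Z_{\mathcal Z}\lesssim\epsilon$ by continuity. It follows that $W_o$ and $\vartheta W_e$ scatter, while $(1-\vartheta^2)W_e\to0$ in $H^1$. Finally, $\vartheta e^{\mp it\wei D}h\mp e^{\mp it\wei D}\sgn(D)h\to0$ in $H^1$, by nonstationary phase and density. This proves Theorem~\ref{thm:even}. \qed

\section{Radiation that does not scatter}\label{s:counter}

Slow waves are almost totally reflected by the solitary wave. We place a cluster of slow waves in front of it and accelerate it twice, by means of small faster waves. The two halves of the cluster are then reflected into the same, shorter, interval of velocities. Infinitely many such steps leave a fixed amount of charge with a single asymptotic velocity, which is impossible for a free wave.

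In this section $f$ vanishes near $0$. Thus $N(Z)=0$ for small $Z$, and $N'(\Phi_p)$ is supported in $|r|\lesssim1$. Fix a small $\epsilon$. We consider only solutions with $\norm{\Psi(0)-\Phi_{\omega_0}}_{H^1}\le\epsilon$, decomposed as in Section~\ref{s:proof}, and we \emph{suppose that $Z$ scatters in $H^1$ for all of them}. Put $a(t)=\tanh\eta(t)$. Unless stated otherwise, constants do not depend on $\epsilon$ or on the parameter $\delta\ll\epsilon^2$ below.

\subsection{Changing the velocity of the solitary wave}

\begin{lemma}\label{lem:compare}
On an interval $[t_0,t_1]$, let $\cG=\p_tS-\cA_0S-N'(\Phi_p)S$ and $\norm S_\cX+\norm\cG_\cY\lesssim\epsilon$. Then
\[
\norm{Z-S}_\cX\lesssim\norm{(Z-S)(t_0)}_{H^1}+\norm\cG_\cY+\norm{\Pi_pS}_{L^2_t}+\epsilon\norm S_\cL .
\]
\end{lemma}

\begin{proof}
The difference $Y=Z-S$ solves \eqref{Z-eq} with the source
\[
H-\cG+\int_0^1\big(N'(\Phi_p+Y+\lambda S)-N'(\Phi_p)\big)S\,d\lambda .
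\]
The integral is supported in $|r|\lesssim1$ and has $\cY$-norm $O(\epsilon\norm S_\cL)$. By \eqref{mod}, $\norm H_\cY\lesssim\epsilon(\norm Y_\cL+\norm S_\cL)$. Apply Proposition~\ref{prop:main}.
\end{proof}

The momentum $P(\Psi)=\frac12\Omega(\Psi_x,\Psi)$ is conserved, and $P(\Psi)=P(\Phi_p)+P(Z)$ because $\Pi_pZ=0$. The term $P(\Phi_p)$ depends only on $(\omega,\eta)$, vanishes at $\eta=0$, and has $\eta$-derivative $\mathsf E$ at $p_0$. With \eqref{Z-eq} and \eqref{mod} this gives
\begin{equation}\label{newton}
\mathsf E\,\dot a=-\Omega\big(Z_x,N'(\Phi_p)Z\big)+O\big(\epsilon\norm{\wei r^{-2}Z}_{H^1}^2\big).
\end{equation}

\begin{lemma}\label{lem:kick}
There are $c>0$ and a smooth solution $B$ of $\p_tB=\cA_0B+N'(e^{-i\omega_0t}\Phi_{\omega_0})B$, bounded in $H^1$ for $t\in\R$, such that $\Pi(e^{i\omega_0t}B)=0$ and $|B|+|B_x|=O(\wei t^{-\infty})$ for $|x|\le c|t|$. Moreover,
\[
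\Theta(t):=-\mathsf E^{-1}\int_{-\infty}^t\Omega\big(B_x,N'(e^{-i\omega_0t'}\Phi_{\omega_0})B\big)dt'\to1\qquad\text{as }t\to+\infty .
\]
\end{lemma}

\begin{proof}
For $\tau$ slightly larger than $1-\omega_0$ we have $E_+>1$, $|E_-|<1$ and $\tau\ne2\omega_0$. Impose three linear conditions on the four-dimensional solution space of \eqref{channels}: $z_-$ decays at both ends, and $z_+$ is outgoing at $+\infty$. They are analytic in $\tau$, so Cramer's rule gives an analytic family of solutions $z_\tau$, nonzero off a discrete set. With $\xi=\xi(E_+)$ and unit vectors $\mathbf n_\pm$,
\[
z_{\tau,+}=c_1\mathbf n_+e^{i\xi x}\quad(x\gg1),\qquad z_{\tau,+}=c_2\mathbf n_+e^{i\xi x}+c_3\mathbf n_-e^{-i\xi x}\quad(x\ll-1).
\]
Also $\Pi z_\tau=0$. Suppose that $|c_1|^2=|c_2|^2+|c_3|^2$ for all these $\tau$. Normalize $|z_\tau(0)|=1$ and let $\tau\downarrow1-\omega_0$. Then $c_1$ is bounded, hence so are $c_2$, $c_3$ and $\norm{z_\tau}_{L^\infty}$. A subsequence converges to a nonzero bounded solution at the threshold with $\Pi z=0$. Such a solution is outgoing, contrary to \eqref{no-out}.

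Choose a real $0\ne\chi\in C_c^\infty$ on whose support $|c_1|^2-|c_2|^2-|c_3|^2$ has a fixed sign, and put
\[
B=e^{-i\omega_0t}\int\chi(\tau)\big(e^{-i\tau t}z_{\tau,+}+\overline{e^{-i\tau t}z_{\tau,-}}\big)d\tau .
\]
Nonstationary phase gives the decay in a cone. It also shows that $B$ is asymptotic in $H^1$ to the free wave with amplitude $c_2$ as $t\to-\infty$, and to those with amplitudes $c_1$, $c_3$ as $t\to+\infty$. Hence
\[
-\mathsf E\,\Theta(+\infty)=P(B)\big|_{t=-\infty}^{t=+\infty}=\pi\int\chi^2\frac{\xi^2}{E_+}\big(|c_1|^2-|c_2|^2-|c_3|^2\big)d\tau\ne0 .
\]
The parity map reverses the sign of $P$. Apply it if necessary, and multiply $B$ by a real constant.
\end{proof}

\subsection{A moving mirror}

Regard $u,v$ as $\R^2$-valued. A \emph{packet} is a free solution $(\Re W,\Re\p_+W)$, where $W=e^{-it\wei D}W(0)$ is $\C^2$-valued and $\hat W(0)\in C_c^\infty$. Its \emph{velocities} are the numbers $\xi/\wei\xi$, $\xi\in\operatorname{supp}\hat W(0)$. A packet decays rapidly away from the cone of its velocities. Packets that avoid a given finite set of velocities are dense among the free $H^1$ solutions.

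Put $y_*(t)=y(t_0)+\int_{t_0}^ta$. By a \emph{mirror solution} we mean a solution of
\[
W_{tt}-W_{xx}+W=0\quad(x\ne y_*(t)),\qquad W(t,y_*(t))=0,
\]
with Schwartz data at $t_0$ that vanish near $y_*(t_0)$. The curve is $C^2$ and timelike, so the solution exists by the method of characteristics. The Hermitian form $\mathsf Q(W,W')=\frac i2\int(W'^*W_t-W_t'^*W)$ is conserved on each side of the mirror. With $\mathsf e=\frac12(|W_t|^2+|W_x|^2+|W|^2)$ and $\mathsf p=-\Re W_t^*W_x$, we have
\begin{equation}\label{KG-laws}
\p_t\mathsf e+\p_x\mathsf p=0,\qquad\p_t\mathsf p+\p_x(\mathsf e-|W|^2)=0 .
\end{equation}

\begin{lemma}\label{lem:mirror}
Suppose that $\sup|a|+\int|\md|\le3\delta/\epsilon$ on $[t_0,t_1]$. If a mirror solution satisfies
\begin{equation}\label{slow}
\norm W_{L^2}\lesssim\epsilon,\qquad\norm{W_x}_{L^2}+\norm{W_t+iW}_{L^2}\lesssim\delta
\end{equation}
at $t_0$, then it does so on $[t_0,t_1]$. For a fixed mollifier $k\in C_c^\infty(\R_x)$, the function $S=k*(\Re W,\Re\p_+W)$ satisfies
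\[
\sup_t\big(\norm{S-(\Re W,\Im W)}_{L^2}+\norm{S_x}_{L^2}\big)\lesssim\delta,\qquad\norm S_\cL+\norm{\p_tS-\cA_0S}_\cY\lesssim\sqrt{\epsilon\delta}.
\]
\end{lemma}

\begin{proof}
We work on $x>y_*$; the other side is symmetric. Let $\mathsf F=\frac12(1-a^2)|W_x(t,y_*+0)|^2$ and
\[
\mathsf K=\int\mathsf e-\mathsf Q(W,W)=\tfrac12\int\big(|W_x|^2+|W_t+iW|^2\big).
\]
On the mirror $W_t=-aW_x$, so \eqref{KG-laws} gives $\dot{\mathsf K}=a\mathsf F$ and $\frac d{dt}\int\mathsf p=\mathsf F$. Also $\norm W_{L^2}^2\lesssim|\mathsf Q(W,W)|+\mathsf K$. Hence $\mathsf K_*=\sup\mathsf K$ satisfies
\[
\mathsf K_*\lesssim\delta^2+\frac\delta\epsilon\int\mathsf F\,dt,\qquad\int\mathsf F\,dt\lesssim\epsilon\sqrt{\mathsf K_*}+\mathsf K_* .
\]
This gives \eqref{slow} and $\int\mathsf F\,dt\lesssim\epsilon\delta$. The first bound on $S$ follows, since $\p_+W=-iW+O_{L^2}(\delta)$.

On the whole line, $W_{tt}-W_{xx}+W$ is a point mass at $y_*(t)$ whose weight is at most the jump of $W_x$. Since $|y-y_*|\le1$, we get $\norm{\p_tS-\cA_0S}_\cY\lesssim\sqrt{\epsilon\delta}$. Next, with $h=e^{-4(x-y_*)}$,
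\[
\frac d{dt}\int h\,\mathsf p=\mathsf F-4\int h\,(\mathsf e-|W|^2-a\mathsf p),\qquad\int h|W|^2\le\frac14\int h|W_x|^2 ,
\]
where the inequality follows by integration by parts. Thus $\iint h\,\mathsf e\lesssim\epsilon\delta$, and $\iint_{|r|\le2}|S|^2\lesssim\epsilon\delta$. The free case of \eqref{virial} now gives $\norm S_\cL^2\lesssim\epsilon\delta+\sqrt{\epsilon\delta}\,\norm S_\cL$.
\end{proof}

\subsection{The inductive step}

Let $K=[-96,-80]$. Call a solution \emph{$\delta$-prepared} if $|a(\infty)+100\delta|\le\delta/10$. Put
\[
\mu_\delta(\Psi)=\lim_{t\to\infty}\norm{Z(t)}_{L^2(t\delta K)} .
\]
The limit exists because $Z$ scatters.

\begin{proposition}\label{prop:step}
Let $\delta\le\delta_0(\epsilon)$, and let $\Psi^o$ be $\delta$-prepared, with $\norm{\Psi^o(0)-\Phi_{\omega_0}}_{H^1}\le\epsilon/2$. For every $L$ there is a $\frac34\delta$-prepared solution $\Psi$ such that $\Psi(0)=\Psi^o(0)$ on $[-L,L]$ and
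\[
\norm{\Psi(0)-\Psi^o(0)}_{H^1}\le C\sqrt\delta,\qquad\mu_{3\delta/4}(\Psi)\ge\mu_\delta(\Psi^o)-C\sqrt\delta .
\]
\end{proposition}

\begin{proof}
Approximate the scattering state of $Z^o$, to within $\delta$ in $H^1$, by a packet whose velocities avoid $\pm4\delta/\epsilon$, $a^o(\infty)$ and the endpoints of $\delta K$. Split it as $W^f+W^s$, with speeds above and below $4\delta/\epsilon$. Let $W^c$ be the part of $W^s$ with velocities in $\delta K$. Then $\norm{W^c}_{L^2}=\mu_\delta(\Psi^o)+O(\delta)$. We choose $t_0$ large depending on these packets, and then $T$ large depending on $t_0$ and $L$.

\smallskip\noindent
{\bf The new data.} Put $T_1=3T$, $T_2=7T$, $d_1=-79\delta-a^o(t_0)\approx21\delta$, $d_2=4\delta$, and
\[
B_j(t,x)=\sqrt{d_j}\;g_jB(t-T_j,x-y_j),\qquad|y_j|\le cT_j/2,\qquad g_j\in\R^{2\times2},\quad\norm{g_j}\le2 .
\]
Let $\Psi(0)=\Psi^o(0)+\vartheta\cdot(B_1+B_2)(0)$, where the cutoff $\vartheta$ is zero for $|x|\le cT/2$ and one for $|x|\ge cT$. Let $p(t)$ and $Z$ refer to this solution. The map $(y_j,g_j)_{j=1,2}\mapsto(y(T_j),g(T_j))_{j=1,2}$ is continuous. Since $|\dot y|\lesssim\epsilon$, it maps the compact convex parameter set into itself. By Brouwer's theorem we may assume that $y_j=y(T_j)$ and $g_j=g(T_j)$.

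Up to time $t_0$ the modification stays where the equation is linear. Hence, as $T\to\infty$,
\[
p(t_0)=p^o(t_0)+o(1),\qquad Z(t_0)=Z^o(t_0)+(B_1+B_2)(t_0)+o_{H^1}(1).
\]
The function $B_j$ solves the equation linearized at $g_je^{-i\omega_0(t-T_j)}\Phi_{\omega_0}(\cdot-y_j)$. The parameters of this wave differ from $p(t)$ by $O(\epsilon\wei{t-T_j})$. For large $|t-T_j|$, both potentials are supported in the cone where $B_j$ decays rapidly. Therefore
\begin{equation}\label{Bj}
\norm{\wei r^{-2}B_j(t)}_{H^1}\lesssim\sqrt\delta\,\wei{t-T_j}^{-2},\qquad
\norm{(\p_t-\cA_0-N'(\Phi_p))B_j}_\cY+\norm{\Pi_pB_j}_{L^2_t}\lesssim\epsilon\sqrt\delta .
\end{equation}

\smallskip\noindent
{\bf The trajectory.} At time $t_0$, the waves $W^s$ and $W^c$ are $O(t_0^{-\infty})$ near $y(t_0)$. Cut them off there, and let $\tilde W^s$, $\tilde W^c$ be the corresponding mirror solutions. Let $S^s$ be obtained from $\tilde W^s$ as in Lemma~\ref{lem:mirror}. Let $S^f$ be the packet given by $W^f$, and put $S=S^f+S^s+B_1+B_2$. Then $\norm{(Z-S)(t_0)}_{H^1}\lesssim\delta$.

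Suppose that $\int_{t_0}^{t_1}|\md|\le\delta/\epsilon$. On $[t_0,t_1]$ we then have $|a|\le2\delta/\epsilon$ and $|y|\le3\delta t/\epsilon$, so $\norm{S^f}_\cL\le\delta$ for large $t_0$. Lemmas~\ref{lem:compare} and~\ref{lem:mirror} and \eqref{Bj} give
\begin{equation}\label{approx}
\norm{Z-S}_\cX+\norm{Z-B_1-B_2}_\cL\lesssim\sqrt{\epsilon\delta}.
\end{equation}
By \eqref{mod}, $\int_{t_0}^{t_1}|\md|\lesssim\delta$. This improves the hypothesis, so all these bounds hold on $[t_0,\infty)$. Inserting \eqref{approx} into \eqref{newton}, we find
\[
a(t)=a^o(t_0)+d_1\Theta(t-3T)+d_2\Theta(t-7T)+O(\sqrt\epsilon\,\delta).
\]
Thus, outside neighborhoods of $3T$ and $7T$ of bounded length, $a$ is within $\delta/20$ of
\[
a^o(t_0)\quad(t<3T),\qquad-79\delta\quad(3T<t<7T),\qquad-75\delta\quad(t>7T).
\]
In particular, $\Psi$ is $\frac34\delta$-prepared. Also $y_*(t)/(\delta t)$ is within $1/4$ of the nondecreasing function obtained from the exact velocities $-100$, $-79$, $-75$. That function equals $-100$ up to $3T$, equals $-88$ at $7T$, and exceeds $-79.6$ after $20T$. It follows that $y_*(t)/t\in\delta K$ only for $t\in[3T,20T]$. For such $t$, outside the two neighborhoods,
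\begin{equation}\label{reflected}
2a(t)-y_*(t)/t\in[-70.5\,\delta,\,-61.5\,\delta].
\end{equation}

\smallskip\noindent
{\bf Reflection of the cluster.} In this step constants may depend on $\delta$ and $W^c$, but not on $t_0$ or $T$. By stationary phase,
\[
W^c(t,x)=t^{-1/2}e^{-i\sqrt{t^2-x^2}}A(x/t)+O(t^{-3/2}),
\]
with $A$ smooth and supported in $\delta K$, and with the same bound for the first derivatives of the remainder. Let $b(t)$ be the main term at $x=y_*(t)$. It is supported in $[3T,20T]$, and $|b|+|\dot b|\lesssim T^{-1/2}$. Choose $\chi\in C_c^\infty$ supported where $\xi/\wei\xi\in(-72\delta,-60\delta)$ and equal to one where $\xi/\wei\xi\in[-71\delta,-61\delta]$. Define the free wave
\[
W^r(t,x)=\frac1{2\pi}\iint e^{i\xi(x-y_*(t'))-i\wei\xi(t-t')}\chi(\xi)\Big(\frac\xi{\wei\xi}-a(t')\Big)b(t')\,d\xi\,dt' .
\]
The mean velocity of the mirror over any long time interval is at most $-74\delta$. Integration by parts in $\xi$ therefore has two consequences. The energy of $W^r(t_0)$ in $x>y_*(t_0)$ is $O(T^{-\infty})$. At $x=y_*(t)$, the $\xi$-integral and its $t$-derivative are $O(\wei{t-t'}^{-\infty})$.

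We claim that $W^r(t,y_*(t))-b(t)\to0$ in $H^1(t_0,\infty)$ as $T\to\infty$. This function and its derivative are $O(T^{-1/2})$, with rapid decay away from $[3T,20T]$. So we may discard the times outside that interval, and any set of measure $o(T)$. Fix $\Lambda\gg1$. Since $a$ has bounded variation, it varies by at most $T^{-1/2}$ on $[t-\Lambda,t+\Lambda]$ for all $t$ outside a set of measure $O(\Lambda\sqrt T)$. For such $t$ and $|t-t'|\le\Lambda$,
\[
b(t')=b(t)e^{i\lambda(t-t')}+o(T^{-1/2}),\qquad\lambda=\wei{\xi_0}-a(t)\xi_0,\qquad\xi_0/\wei{\xi_0}=y_*(t)/t .
\]
Freeze $a$ at $a(t)$, take $\wei\xi-a(t)\xi$ as the variable of integration, and use Fourier inversion. This gives
\[
W^r(t,y_*(t))=\chi(\xi_1)b(t)+T^{-1/2}\big(O(\Lambda^{-1})+o(1)\big),
\]
where $\xi_1$ is the other root of $\wei\xi-a(t)\xi=\lambda$. The same holds for the $t$-derivative, with the factor $-i\lambda$. When $b(t)\ne0$, the velocity of $\xi_1$ is $2a(t)-y_*(t)/t+O(\delta^3)$, so $\chi(\xi_1)=1$ by \eqref{reflected}. The claim follows.

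On $x>y_*$ consider $V=\tilde W^c-W^c+W^r$. Its energy at $t_0$ and the $H^1(t_0,\infty)$ norm of its boundary value $V_0(t)$ are as small as we wish, if $t_0$ and then $T$ are large. On the mirror $V_t=\dot V_0-aV_x$. Thus \eqref{KG-laws} gives
\[
\frac d{dt}\int_{y_*}^\infty\Big(\mathsf e-\frac{\mathsf p}2\Big)dx=\Big(\mathsf p-a\mathsf e-\frac12\big(\mathsf e-|V|^2-a\mathsf p\big)\Big)\Big|_{x=y_*}\le C\big(|V_0|^2+|\dot V_0|^2\big).
\]
So $V$ stays small. By the reflected inequality, $\tilde W^c$ stays small on $x<y_*$. As $t\to\infty$, the wave $W^c$ leaves the region $x>y_*$, and $W^r$ concentrates in $t\delta[-72,-60]=\frac34t\delta K$. We conclude that for large $t$ the $L^2$ norm of $\tilde W^c(t)$ outside $\frac34t\delta K$ is at most $\delta$.

\smallskip\noindent
{\bf The charge.} By \eqref{slow}, the conserved form $\mathsf Q$ agrees on $\tilde W^s$, $\tilde W^c$ with the $L^2$ product, up to $O(\delta)$. Hence, with $\mu=\mu_\delta(\Psi^o)$, both $\langle\tilde W^s,\tilde W^c\rangle$ and $\norm{\tilde W^c}_{L^2}^2$ equal $\mu^2+O(\delta)$ at all times. By the Cauchy--Schwarz inequality, $\norm{\tilde W^s(t)}_{L^2(\frac34t\delta K)}\ge\mu-C\sqrt\delta$ for large $t$. On this interval $S^f\to0$ in $L^2$, and $\norm{B_j}_{L^2}\lesssim\sqrt\delta$. Lemma~\ref{lem:mirror} and \eqref{approx} finish the proof.
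\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}

Let $\delta_0\ll\epsilon^2$ and $\delta_n=(3/4)^n\delta_0$. Take $\Psi_0(0)=\Phi_{\omega_0,\eta_0}+S(0)$, where $\tanh\eta_0=-100\delta_0$. Here $S$ is a packet of $H^1$ norm $\epsilon/4$ with velocities inside $\delta_0K$, translated by $x_0\to+\infty$. As long as $\int|\md|\le\delta_0/20$, we have $\norm S_\cL=o(1)$. Lemma~\ref{lem:compare} and \eqref{mod} then give $\norm{Z-S}_\cX+\int|\md|=o(1)$. So for large $x_0$ the solution $\Psi_0$ is $\delta_0$-prepared, and $\mu_{\delta_0}(\Psi_0)\ge\epsilon/5$.

Apply Proposition~\ref{prop:step} repeatedly. Since $\sum\sqrt{\delta_n}\ll\epsilon$, we obtain $\delta_n$-prepared solutions $\Psi_n$ with $\mu_{\delta_n}(\Psi_n)\ge\epsilon/6$, whose data converge in $H^1$ and stay within $\epsilon/2$ of $\Phi_{\omega_0}$. Once $\Psi_n$ is constructed, choose $t_n\ge n$ so large that, with $K_n=t_n\delta_nK$,
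\begin{equation}\label{trapped}
\norm{\Psi_n(t_n)}_{L^2(K_n)}\ge\epsilon/7,\qquad\norm{\Psi_n(t_n)}_{L^\infty(K_n)}\le1/n .
\end{equation}
Make all later modifications outside $[-2t_n,2t_n]$. By finite speed of propagation, the solution $\Psi$ with the limiting data satisfies \eqref{trapped} for all $n$.

Write $\Psi=\Phi_p+Z$. Since $\norm{Z(t)}_{L^\infty}\to0$, the second bound in \eqref{trapped} shows that $\sup_{K_n}|\Phi_{p(t_n)}|\to0$. As $\Phi_p$ is bounded in $L^1$, also $\norm{\Phi_{p(t_n)}}_{L^2(K_n)}\to0$. If $Z$ scatters, then $\norm{Z(t_n)}_{L^2(K_n)}\to0$, because $K_n/t_n$ shrinks to $\{0\}$ and packets avoiding the velocity $0$ are dense. This contradicts the first bound in \eqref{trapped}. \qed

\appendix
\section{Appendix: Verification of the spectral assumption}

We prove Proposition~\ref{prop:example}. The reduction to two Schr\"odinger problems follows the pattern of \cite{BC19,BCLM}. The factorization below goes back to \cite{CGNT}, and was used to exclude internal modes in \cite{Mar,Ria}.

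Let $f_0(s)=2s+\sigma(3s^2-2s^3)$ and $F_0=\int_0^sf_0$. Let $\varphi(Y)>0$ be the even decaying solution of $\varphi''=\varphi-f_0(\varphi^2)\varphi$; it tends to $\operatorname{sech}Y$ as $\sigma\to0$. With $s=\varphi^2$, put
\[
\ell_-=-\p_Y^2+1-f_0(s),\qquad\ell_+=\ell_--2sf_0'(s).
\]
Their kernels are spanned by $\varphi$ and $\varphi'$. For small $\sigma$ we have $\langle\ell_+^{-1}\varphi,\varphi\rangle\ne0$, since the value at $\sigma=0$ is $-1/2$. Consider the two problems
\[
{\rm(I)}\quad(\ell_-\mp\Lambda)A_\pm=sf_0'(s)(A_++A_-),\quad\Re\Lambda\ge0;\qquad\qquad{\rm(II)}\quad\ell_-A_+=\Lambda A_+,\quad\Lambda\in\C.
\]
Call a solution outgoing if it is bounded and $A_\pm'-ik_\pm\sgn(Y)A_\pm\to0$ at infinity, for some roots $k_\pm$ of $k_\pm^2=\pm\Lambda-1$ with $\Im k_\pm\ge0$.

\begin{lemma}\label{lem:nls}
For small $\sigma>0$, problems {\rm(I)} and {\rm(II)} have no nonzero outgoing solutions with $\Lambda\ne0$.
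\end{lemma}

\begin{proof}
Let $\zeta=\varphi'/\varphi$ and $S=\p_Y-\zeta$. Then $\zeta'=F_0/s-f_0$ and $\ell_-=S^*S$. Put $m_+=SS^*$ and $m_-=\ell_+-6\zeta'$. The symmetric fourth order operators $S\ell_+S^*$ and $S^*m_-S$ have the same coefficients of $\p_Y^4$ and $\p_Y^2$, and both annihilate $\varphi$. So they are equal, and
\[
S^2\ell_+\ell_-=m_+m_-S^2,\qquad S\ell_-=m_+S .
\]
One computes $m_\pm=-\p_Y^2+1+V_\pm$, with $V_+=\sigma(s^2-s^3)$ and $V_-=\sigma(5s^3-3s^2)$. Since $\int\operatorname{sech}^4=4/3$ and $\int\operatorname{sech}^6=16/15$,
\begin{equation}\label{signs}
\int V_+=\tfrac4{15}\sigma+O(\sigma^2),\qquad\int\tfrac12(V_++V_-)=\tfrac45\sigma+O(\sigma^2).
\end{equation}

In (I), $q=A_+-A_-$ satisfies $\ell_-q=\Lambda(A_++A_-)$ and $\ell_+\ell_-q=\Lambda^2q$. Put $U_\pm=(\Lambda^{-1}m_-\pm1)S^2q$. Then
\[
(-\p_Y^2-k_\pm^2)U_\pm=-VU_\pm-\tilde VU_\mp,\qquad V=\tfrac12(V_++V_-),\quad\tilde V=\tfrac12(V_+-V_-).
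\]
Since $\Im k_-\ge1$, at each end $q$ is a multiple of $e^{ik_+|Y|}$ up to an exponentially decaying term. Hence $U_+$ is outgoing, $U_-$ decays, and $\norm{U_-}_{L^\infty}\lesssim\sigma\norm{U_+}_{L^\infty}$. In (II) put $U_+=SA_+$; it solves the first of these equations with $V=V_+$ and $U_-=0$.

In both cases write $U=U_+$ and $k=k_+$. Integrating the equation for $U'-ik\sgn(Y)U$ from infinity gives
\[
U=U(0)e^{ik|Y|}+O(\sigma\norm U_{L^\infty}),\qquad2ikU(0)=\int e^{ik|Y|}(VU+\tilde VU_-).
\]
If $U\ne0$, then $2ik=\int e^{2ik|Y|}V+O(\sigma^2)$. So $k=O(\sigma)$, and $-2\Im k=\int V+O(\sigma^2)>0$ by \eqref{signs}. This is impossible. Hence $S^2q=0$ in (I), so $q\in\operatorname{Span}\{\varphi,Y\varphi\}$ and $\Lambda^2q=\ell_+\ell_-q=0$. In (II), $SA_+=0$ and $\Lambda A_+=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Fix $\sigma$, let $\delta\to0$, and put $Y=\delta x$. We have $2\delta^{-2}F=F_0+O(\min(s,\delta)^2)$, so \eqref{exist} holds. By \eqref{first-int}, $s=\phi^T\beta\phi$ satisfies
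\[
s_Y^2=4s\big(s-2\delta^{-2}F(s)\big)\big(1+O(\delta^2)\big).
\]
Hence $\phi_1\to\varphi$ locally uniformly in $Y$, $\phi_1\lesssim e^{-|Y|/2}$, and $\phi_2=O(\delta\phi_1)$.

Let $z\ne0$ be outgoing. By the symmetry $(\tau,z_+,z_-)\mapsto(-\bar\tau,\bar z_-,\bar z_+)$, assume $\Re\tau\ge0$. Write \eqref{evp} as $(D_m-E)z_\pm=h_\pm$, with $E=\omega_0\pm\tau$ and $|h_\pm|\lesssim\delta^2e^{-|Y|}|z|$. If $\xi_\pm=\xi(\tau\pm\omega_0)\ne0$, then
\[
z_\pm=(D_m+E)\frac{ie^{i\xi_\pm|x|}}{2\xi_\pm}*h_\pm,\qquad\norm{z_\pm}_{L^\infty}\lesssim\delta\big(1+|\xi_\pm|^{-1}\big)\sup e^{-|Y|/2}|z| .
\]
So one of $\xi_\pm$ is $O(\delta)$. This leaves two cases, with $\Lambda$ bounded:
\[
{\rm(I)}\quad\tau=\delta^2\Lambda/2,\qquad\qquad{\rm(II)}\quad\tau=2\omega_0+\delta^2\Lambda/2 .
\]
Normalize $\sup e^{-|Y|/2}|z|=1$. In case (II), $z_+=O(\delta)$. The functions $z_\pm$ in case (I), and $\sigma_1z_-$ in case (II), solve equations of the above form with $E=1+O(\delta^2)$. Write such a function as $(A,-\delta A_1/(1+E))$ and put $k=\xi/\delta$. Then
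\[
A_Y=A_1+O(\delta e^{-|Y|/2}),\qquad\p_YA_1=-k^2A+O(e^{-|Y|/2}).
\]
The outgoing condition gives $A_1-ik\sgn(Y)A=O(e^{-|Y|/2})$. Since $\Im k\ge0$, both $A$ and $A_1$ are bounded uniformly in $Y$ and $\delta$. By the Arzel\`a--Ascoli theorem, along any sequence $\delta\to0$ a subsequence converges to a nonzero outgoing solution of problem (I) or (II), respectively.

The pair $z_+=z_-=\delta^2\p_\omega\phi$ solves \eqref{evp} at $\tau=0$ with the additional source $\delta^2\phi$, and the same argument applies to it. It stays bounded, for otherwise normalization would produce an even element of $\ker\ell_+$. Here $k\to i$, so it also decays exponentially, uniformly in $\delta$. Thus $\delta^2\p_\omega\phi\to(2\ell_+^{-1}\varphi,0)$ in $L^1(dY)$, and $Q'(\omega_0)\ne0$ for small $\delta$.

Finally, suppose that \eqref{no-out} fails along a sequence $\delta\to0$. By Lemma~\ref{lem:nls}, the limiting solution has $\Lambda=0$. In case (I), $A_+-A_-\in\C\varphi$ and $A_++A_-\in\C\varphi'$. The condition $\Pi z=0$ includes $z_+-z_-\perp\p_\omega\phi$ and $z_++z_-\perp\phi^\sharp$. In the limit, $A_+-A_-\perp\ell_+^{-1}\varphi$ and $A_++A_-\perp Y\varphi$, so $A_\pm=0$. In case (II), $A_+\in\C\varphi$, while $z_-\perp\sigma_1\phi$ gives $A_+\perp\varphi$. In both cases the limit vanishes, a contradiction.
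\end{proof}

\end{document}
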